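\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[One-relator groups are hyperlinear]{Connes embeddability from free Fisher information: one-relator groups are hyperlinear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L54; Secondary 46L10, 46L57, 20F05}
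\keywords{Free Fisher information; Connes embeddability; free transport; hyperlinear group; one-relator group}

\begin{abstract}
We prove a transport inequality for non-microstates free Fisher information in which the transport is realized by automorphisms of $M*L(\F_\infty)$. No regularity is required of the derivations or of their conjugate variables. We deduce that hyperlinearity is preserved by amalgamated free products and HNN extensions over $\ell^2$-independent free subgroups. In particular, the von Neumann algebra of every one-relator group is Connes embeddable.
\end{abstract}
\maketitle

\section*{Introduction}

Voiculescu gave two definitions of the free entropy of a self-adjoint tuple $X=(X_1,\dots,X_n)$. The first one (see \cite{Vo3}) counts matricial microstates. It has no content unless $W^*(X)$ is \emph{Connes embeddable}, i.e.\ embeds in an ultrapower of the hyperfinite II$_1$ factor. The second one \cite{Vo5} is built from the free Fisher information $\Phi^*(X)$ and involves no matrices. Dabrowski \cite{Da1} showed that $\Phi^*$ carries structural information: if $n\ge2$ and $\Phi^*(X)<\infty$, then $W^*(X)$ is a factor without property $\Gamma$. Further indecomposability results followed in \cite{DI}. In these works Fisher information replaces microstates when the latter are not known to exist. Since microstates do not always exist \cite{MIP}, one would like to know whether Fisher information can also be used to construct them.

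We show here that it can, and we apply this to a classical test case: \emph{every one-relator group is hyperlinear}, that is, has a Connes embeddable von Neumann algebra (Theorem \ref{onerel}). The question of approximating one-relator groups was raised by N.~Brown (see \cite{Pe,Ba}). To our knowledge it was settled only for particular classes, notably for the groups with torsion, which are residually finite \cite{Wi}. The difficulty is that one-relator groups are built by iterated HNN extensions over free groups, whereas the general permanence theorem \cite{BDJ} requires the amalgam to be amenable. We prove that \emph{amalgamated free products and HNN extensions over a free subgroup $F\le\Gamma$ preserve hyperlinearity whenever the cocycles $F\to\ell^2\Gamma$ approximately extend to $\Gamma$} (Theorem \ref{groups}). The method says nothing about the stronger property of soficity.

More precisely, let $\delta_1,\dots,\delta_n$ be real derivations from a weakly dense $*$-subalgebra of a tracial von Neumann algebra $M$ into $L^2(M)\otimes L^2(M)$, with conjugate variables $\xi_i=\delta_i^*(1\otimes1)$. Let $Y$ be a self-adjoint $n$-tuple in their domain, and let $S$ consist of $n$ of the free semicircular generators of $L(\F_\infty)$. Our analytic result (Theorem \ref{transport}) is the inequality
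\begin{equation}\label{intro}
\inf_{\theta\in\Aut(M*L(\F_\infty))}\|\theta(Y)-S\|_2\le\|\xi-Y\|_2+\Big(\sum_{i,j}\|\delta_i(Y_j)-\mathbf 1_{i=j}\,1\otimes1\|_2^2\Big)^{1/2}.
\end{equation}
For the free difference quotients, the square of the right side is $\Phi^*(Y)+\|Y\|_2^2-2n$. Bounds of this kind are known for the free Wasserstein distance \cite{BV,Da2,Ce}. That distance is an infimum over arbitrary couplings, which need not be Connes embeddable even when their marginals are \cite{GJNS}. In \eqref{intro} the coupling lives in $M*L(\F_\infty)$, and the whole of $M$ is transported along with $Y$.

To see why this should hold, suppose that the right side vanishes. Then $x\mapsto\sum_i\delta_i(x)\#S_i$, $S_i\mapsto-Y_i$, where $(p\otimes q)\#S_i=pS_iq$, is a trace preserving derivation of $M*W^*(S)$. If we could exponentiate it, a quarter turn would carry $Y$ to $S$. So $W^*(Y)$ would be a free factor, and an amalgamated free product over it would sit in an ordinary free product.

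Such flows, and their stochastic versions, have been constructed under analyticity, Lipschitz or algebraicity assumptions \cite{Sh2,Da2,GS,DI}. Flows of finitely supported cocycles underlie the recent isomorphism of the free group factors \cite{OA}, and free complementation is exploited in \cite{Sh3,Sh4}. For a one-relator group, however, the relevant derivations involve the inverse of a Fox derivative, and no regularity is available. We therefore do not exponentiate. We perform the quarter turn with conditional expectations onto kernels of derivations, and we prove that all products of such expectations are weak limits of automorphisms (Theorem \ref{density}). The key estimate is that Fisher information decreases on average along a randomized discretization of the free Langevin equation. The conclusion follows by Baire category, as in the Burton--Rothstein approach to Ornstein theory (see \cite{BKS}).

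The first section introduces the semigroup generated by these conditional expectations. The second one proves that automorphisms are dense in it. The third one contains \eqref{intro} and its consequence for amalgamated free products, and the last one deals with groups.

\section{Markov operators coming from derivations}

We begin with notation. Von Neumann algebras carry a faithful normal tracial state $\tau$ and, except for ultrapowers, have separable predual. Homomorphisms preserve the trace. We write $E_Q$ for the conditional expectation onto a subalgebra $Q$, and $\dist(f,Q)=\|f-E_Qf\|_2$. Operators act on tuples coordinatewise, and $\|f\|_2^2=\sum_j\|f_j\|_2^2$.

A \emph{semicircular family} is a finite or countable free family of standard semicircular elements. For such a family $G$ we put $N\langle G\rangle=N*W^*(G)$. The letter $L$ denotes a copy of $L(\F_\infty)$, generated by an infinite semicircular family.

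We identify $\cH_N=L^2(N)\otimes L^2(N)$ with $L^2(N\bar\otimes N^{op})$, so that the bimodule structure is $x\zeta y=(x\otimes y)\zeta$. The norm $\|\cdot\|_1$ is that of $L^1(N\bar\otimes N^{op})$. The adjoint in this algebra is $(p\otimes q)^\star=p^*\otimes q^*$. The map $(p\otimes q)^\dagger=q^*\otimes p^*$ is a conjugate linear automorphism of it, and we call $a$ \emph{real} if $a^\dagger=a$.

We use the following standard facts \cite{VDN,Sh1,Vo5}. The space $L^2(N\langle G\rangle)$ is the orthogonal sum of its \emph{chaoses}. The $k$-th chaos is the orthogonal complement of the polynomials of degree $<k$ in the closure of those of degree $\le k$, for polynomials in $G$ with coefficients in $N$. The map $a\mapsto a\#G=\sum_ja_j\#G_j$ is an isometry from $\bigoplus_j\cH_N$ onto the first chaos, and we write
\[
w=w_0+w_1\#G+\cdots,\qquad w_0=E_Nw .
\]
The free difference quotients $\partial_j=\partial_{G_j:N}$ satisfy $\partial_j^*(a)=a\#G_j$ for $a\in\cH_N$, and $\sum_j\partial_j^*\bar\partial_j$ equals $k$ on the $k$-th chaos. A contraction $t$ of the closed real span of $G$ has a second quantization $\mathcal F(t)$, which fixes $N$ and acts by $t^{\otimes k}$ on the $k$-th chaos. It depends weakly continuously on $t$. It is an automorphism if $t$ is orthogonal, and a conditional expectation if $t$ is a projection.

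A derivation $\delta:A\to\cH_N$ on a weakly dense unital $*$-subalgebra $A\subset N$ is \emph{admissible} if $\delta(x^*)=\delta(x)^\dagger$ and if it has a conjugate variable, i.e.\ a vector $\xi\in L^2(N)$ with $\langle\delta(x),1\otimes1\rangle=\langle x,\xi\rangle$ for $x\in A$. This is the class of derivations used in \cite{Sh2,CN}. We take kernels after closing in $L^1$.

\begin{lemma}\label{kernel}
Let $\delta:A\to\cH_N$ be admissible, with conjugate variable $\xi$.
\begin{enumerate}
\item[(i)] The set of $\|\cdot\|_2$-limits of sequences $w^k\in A$ with $\|\delta(w^k)\|_1\to0$ is $L^2(Q)$ for a von Neumann subalgebra $Q$, denoted $\ker\delta$. Moreover $E_Q\xi=0$.
\item[(ii)] Let $a=(a_j)$ be a finitely supported family of real elements of $\cH_N$. Extend $\delta$ to a derivation $\delta^a$ on the algebra generated by $A$ and $G$ by $\delta^a(G_j)=a_j$. Then $\delta^a$ is admissible on $N\langle G\rangle$, with conjugate variable $\xi+a^\star\#G$, and
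\begin{equation}\label{slice}
(E_N\otimes E_N)\delta^a(w)=\delta(w_0)+\sum_jw_{1,j}\,a_j .
\end{equation}
\item[(iii)] $\ker\delta^0=Q\langle G\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The set $K$ in question is a closed self-adjoint subspace, orthogonal to $\xi$. For $y=y^*\in A$, the derivatives of the Taylor polynomials of $e^{iy}$ converge in $\cH_N$ to $i\int_0^1e^{iry}\delta(y)e^{i(1-r)y}dr$, whose $L^1$ norm is at most $\|\delta(y)\|_1$. By the Leibniz rule, $K$ therefore contains all finite products of unitaries $e^{iw}$ with $w=w^*\in K$. If $Q$ is the von Neumann algebra they generate, then $L^2(Q)\subset K\subset L^2(Q)$.

(ii) The extension exists by algebraic freeness, and $\delta^a=\delta^0+\sum_j\partial_j(\cdot)a_j$. A \emph{reduced word} is an alternating product of centered elements of $A$ and of centered polynomials in $G$; we call the latter $G$-letters. If a reduced word $w$ contains a $G$-letter, then each term of the Leibniz expansion of $\delta^0(w)$ has a leg orthogonal to $N$. Hence $(E_N\otimes E_N)\delta^0=\delta E_N$. Since $(E_N\otimes E_N)\partial_jw=w_{1,j}$, we get \eqref{slice}. Pairing it with $1\otimes1$ gives the conjugate variable.

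(iii) Only the inclusion $\subset$ needs a proof. Let $c$ be $1$ or a reduced word ending with a $G$-letter, and let $c'$ be $1$ or a reduced word beginning with a $G$-letter. The left leg of $\delta^0(c^*)$ and the right leg of $\delta^0(c'^*)$ are orthogonal to $N$. So \eqref{slice} gives
\[
\delta\big(E_N(c^*wc'^*)\big)=(E_N\otimes E_N)\big(c^*\delta^0(w)c'^*\big).
\]
It follows that every $w\in\ker\delta^0$ satisfies $E_N(c^*wc'^*)\in Q$. Thus $w\perp cpc'$ for $p\in L^2(N)\ominus L^2(Q)$, and these vectors span the orthogonal complement of $Q\langle G\rangle$.
\end{proof}

A \emph{Markov operator} on $N$ is a unital, completely positive, trace preserving map, viewed as a contraction of $L^2(N)$. With the weak operator topology, Markov operators form a compact metrizable semigroup. Multiplication is separately continuous, and the adjoint is a homeomorphism. The fixed vectors of a Markov operator form the $L^2$ space of a von Neumann subalgebra, and the Markov operators that are unitary on $L^2(N)$ are the automorphisms.

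If $T$ is Markov on $N$, then $T*\id$, which acts letterwise on reduced words, is Markov on $N\langle G\rangle$ \cite{BD}. The map $T\mapsto T*\id$ is multiplicative and weakly continuous, $T*\id$ commutes with $E_N$, and $E_Q*\id=E_{Q\langle G\rangle}$.

Let $\cS(N)$ be \emph{the smallest weakly closed semigroup containing $\Aut(N)$ and the expectations $E_{\ker\delta}$ for all admissible $\delta$}. It is closed under adjoints. We call a subalgebra $R\subset N$ \emph{saturated} if $E_R\in\cS(N)$, and we call $N$ \emph{stable} if it is of the form $N'*L$.

\begin{lemma}\label{sat}
Let $N$ be stable and $\tilde N=N\langle G\rangle$.
\begin{enumerate}
\item[(i)] There are isomorphisms $\beta_j:N\to\tilde N$ converging pointwise in $\|\cdot\|_2$ to the inclusion. We have $E_N\in\cS(\tilde N)$, $\cS(N)*\id\subset\cS(\tilde N)$ and $E_N\cS(\tilde N)|_N\subset\cS(N)$.
\item[(ii)] A subalgebra $R\subset N$ is saturated in $N$ if and only if it is saturated in $\tilde N$, and then $R\langle G\rangle$ is saturated. Given a subalgebra $Q\subset N$ and a tuple $f$ in $L^2(N)$, there is a smallest saturated $R\supset Q$ with $f\in L^2(R)^n$. We denote it by $[f]_Q$. It is the same in $N$ and in $\tilde N$.
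\item[(iii)] Suppose that $T_k\in\cS(\tilde N)$ fix $Q$ pointwise and that $\|T_kf\|_2\to\|f\|_2$. Then $T_k^*T_kw\to w$ for every $w\in L^2([f]_Q)$. If the $T_k$ are positive Hilbert space operators, then also $T_kw\to w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Relabel the semicircular generators, keeping the first $j$ generators of $L$ fixed. This gives $\beta_j$, and $\beta_j^{-1}T\beta_j\to E_NT|_N$ weakly. A projection of an infinite dimensional real Hilbert space is a weak limit of orthogonal operators, so $E_N$ is a limit of automorphisms. The inclusion $\cS(N)*\id\subset\cS(\tilde N)$ follows from Lemma \ref{kernel}(iii).

(ii) The first assertions follow from (i). Since $(E_RE_{R'}E_R)^k\to E_{R\cap R'}$, finite intersections of saturated subalgebras are saturated. So are arbitrary intersections, by taking decreasing limits. As $N$ is saturated in $\tilde N$, the last assertion follows.

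(iii) A weak limit point $P$ of $T_k^*T_k$ is a positive contraction in $\cS(\tilde N)$ that fixes $Q$ and $f$. Its powers converge to the expectation onto its fixed point algebra. That algebra is thus saturated, and it contains $[f]_Q$. Hence $\langle(1-T_k^*T_k)w,w\rangle\to0$, which implies both assertions.
\end{proof}

\section{Approximation by automorphisms}

Our goal in this section is to approximate the elements of $\cS(N)$ by operators of $\cS(N)$ that lose almost no $L^2$ norm. We fix a stable algebra $N$ and a subalgebra $Q\subset N$, and we write $[\,\cdot\,]$ for $[\,\cdot\,]_Q$. For a self-adjoint $x\in L^2(N)^n$, a number $\sigma>0$ and a semicircular $n$-family $G$, put
\[
N_1=N\langle G\rangle,\qquad f=x+\sigma G,\qquad R=[f],\qquad \xi=\sigma^{-1}E_RG,\qquad\Phi=\|\xi\|_2^2\le n/\sigma^2 .
\]
With $W^*(f)$ in place of $R$, these are Voiculescu's formulas for the conjugate variables and the Fisher information of $f$. The larger algebra $R$ also contains whatever cannot be averaged out by $\cS(N_1)$ while $f$ and $Q$ stay fixed.

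Let $G'$ be a new semicircular $n$-family, $r>0$, $g=f+\sqrt rG'$ and $G''=(\sigma G+\sqrt rG')/\sqrt{\sigma^2+r}$. Lemma \ref{sat} gives
\begin{equation}\label{incl}
[g]\subset R\langle G'\rangle\cap N\langle G''\rangle .
\end{equation}
For $p,q\in N$, the vector $p(\sigma G'_i-\sqrt rG_i)q$ is orthogonal to $N\langle G''\rangle$. Therefore
\begin{equation}\label{score}
r^{-1/2}E_{[g]}(pG'_iq)=\sigma^{-1}E_{[g]}(pG_iq).
\end{equation}

\subsection{A discretized Langevin equation}

The stationary Langevin equation would replace $f$, after a time $h$, by about $f+\sqrt hS-\frac h2\xi$. We regularize $\xi$ by a resolvent, as in \cite{Da1}, and we apply either no drift or twice the drift. The first choice lowers the Fisher information by more than the second one raises it.

\begin{lemma}\label{step}
Let $h>0$ and let $S$ be a new semicircular $n$-family. There are a self-adjoint $v\in L^2(R)^n$, a number $d\ge0$ and an operator $T\in\cS(N_1\langle S\rangle)$ fixing $Q$ with the following properties, where
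\[
f^c=f+\sqrt hS-chv,\qquad\Phi^c=h^{-1}\|E_{[f^c]}S\|_2^2\qquad(c=0,1).
\]
\begin{enumerate}
\item[(a)] $\|v\|_2^2\le\Phi$ and $\langle f,v\rangle\le n+\sqrt{nh\Phi}$.
\item[(b)] $\Phi^0+\Phi^1\le2\Phi-d$.
\item[(c)] $\|Tf-\frac12(f^0+f^1)\|_2\le h(\Phi d)^{1/4}+h^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cE(w)=\sigma^{-2}\sum_i\|\bar\partial_iw\|_2^2$, where $\partial_i=\partial_{G_i:N}$. The tuples $w\in L^2(R)^n$ with $\cE(w)<\infty$ form a Hilbert space $V$ for the squared norm $\|w\|_2^2+h\cE(w)$. Define $v\in V$ by
\begin{equation}\label{EL}
\langle w,v\rangle+h\cE(w,v)=\langle w,\xi\rangle\qquad(w\in V).
\end{equation}
It is self-adjoint by uniqueness. Put $d=\|\xi-v\|_2^2$ and $e=h\cE(v)$. Taking $w=v$, we find
\begin{equation}\label{de}
\langle v,\xi\rangle=\|v\|_2^2+e=\Phi-d-e,\qquad d+e=\langle\xi-v,\xi\rangle\le\sqrt{\Phi d}.
\end{equation}
In particular $\|v\|_2^2\le\Phi$ and $e\le\Phi$. Since $\cE(f)=\langle f,\xi\rangle=n$, taking $w=f$ in \eqref{EL} completes (a).

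We turn to (b). Both algebras $[f^c]$ lie in $R\langle S\rangle$, so $\sigma^{-1}E_{[f^c]}G=E_{[f^c]}\xi$. Let $w=h^{-1/2}E_{[f^0]}S$. By \eqref{score}, $w=E_{[f^0]}\xi$. By \eqref{incl}, $w$ lies in $L^2(N\langle G''\rangle)^n$, and $w'=E_{N_1}w$ lies in $L^2(R)^n$. Now $E_{N_1}$ maps the $k$-th chaos of $G''$ to that of $G$ and multiplies norms by $(1+h/\sigma^2)^{-k/2}$. Since $(1+h/\sigma^2)^k\ge1+kh/\sigma^2$, we get $\|w'\|_2^2+h\cE(w')\le\|w\|_2^2$. By \eqref{EL} and the Cauchy--Schwarz inequality in $V$,
\[
\|w\|_2^2=\langle w',\xi\rangle\le\|w\|_2\,\langle v,\xi\rangle^{1/2}.
\]
Thus $\Phi^0\le\Phi-d-e$.

For $\Phi^1$, fix $i$. The derivation $\sigma^{-1}\partial_i$ is admissible on $N_1$, with conjugate variable $G_i/\sigma$. Extend it as in Lemma \ref{kernel}(ii), sending $S_j$ to
\[
a_j=h^{1/2}\sigma^{-1}\bar\partial_iv_j-h^{-1/2}\mathbf 1_{i=j}\,1\otimes1 .
\]
The closure of this extension vanishes on $N$ and on $f^1$. So its kernel, which is saturated, contains $[f^1]$. By Lemma \ref{kernel}(i), its conjugate variable $G_i/\sigma+a^\star\#S$ is orthogonal to $[f^1]$. In other words,
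\[
h^{-1/2}E_{[f^1]}S_i=E_{[f^1]}\Big(\xi_i+h^{1/2}\sigma^{-1}\sum_j(\bar\partial_iv_j)^\star\#S_j\Big).
\]
The two terms in the parentheses are orthogonal. Summing over $i$ gives $\Phi^1\le\Phi+e$, and (b) follows.

For (c), let $m$ be large and $\phi=\sqrt h/(m\sigma)$. Let $\rho$ be the automorphism fixing $N$ with $\rho(G)=\cos\phi\,G+\sin\phi\,S$ and $\rho(S)=\cos\phi\,S-\sin\phi\,G$. Put $Z=E_{R\langle S\rangle}\rho\in\cS(N_1\langle S\rangle)$. Then
\[
Zf=f+\frac{\sqrt h}mS+O(m^{-2}),\qquad ZS=S-\frac{\sqrt h}m\xi+O(m^{-2}).
\]
Telescoping twice, we obtain
\[
Z^mf=f+\sqrt hS-\frac h{m^2}\sum_{0\le i<j<m}Z^i\xi+O(m^{-1}).
\]
Since $2(1-\cos^k\phi)\le k\phi^2$, we have $\|Zv-v\|_2^2\le\|\rho v-v\|_2^2\le e/m^2$. Hence $\|Z^i\xi-v\|_2\le\sqrt d+\sqrt e\le2(\Phi d)^{1/4}$ for $i\le m$, by \eqref{de}. So $T=Z^m$ satisfies (c) for $m$ large.
\end{proof}

Iterating this step moves $f$ by a prescribed amount with an arbitrarily small loss of norm. From now on $S$ denotes the first $n$ generators of $L$, and $C=4\sqrt n/\sigma$.

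\begin{proposition}\label{langevin}
For all $\eps,\eta>0$ there are a saturated algebra $R'$ with $Q\subset R'\subset R*L$, and an operator $\theta\in\cS(N_1*L)$ fixing $Q$ with range in $L^2(R')$, such that $\|\theta f\|_2\ge\|f\|_2-\eta$ and
\begin{equation}\label{move}
\dist(f+\eps S,R')\le C\eps^2,\qquad\|E_{R'}S\|_2\le C\eps .
\end{equation}
\end{proposition}

\begin{proof}
Let $K$ be large and $h=\eps^2/K$. After an orthogonal change of the generators of $L$, we may write $\eps S=\sqrt h\,(S^1+\dots+S^K)$, where the $S^k$ are disjoint $n$-tuples of generators. Let $c_1,\dots,c_K$ be independent uniform random elements of $\{0,1\}$.

Starting from $f_0=f$, define tuples $f_k$ in $L^2(N_1\langle S^1,\dots,S^k\rangle)$ by
\[
f_{k+1}=f_k+\sqrt hS^{k+1}-c_{k+1}hv_k .
\]
Here $R_k,\Phi_k,v_k,d_k,T_k$ are the objects associated with $f_k$ in Lemma \ref{step}. For $k\ge1$ that lemma is applied with $N_1\langle S^1,\dots,S^{k-1}\rangle$, $S^k$ and $\sqrt h$ in place of $N$, $G$ and $\sigma$. These objects depend only on $c_1,\dots,c_k$. By (b),
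\begin{equation}\label{dissip}
\E\Phi_k\le\Phi,\qquad\sum_{k<K}\E d_k\le2\Phi .
\end{equation}
Extend each $T_k$ to $N_1*L$ by free product with the identity. We put $R'=R_K$ and $\theta=E_{R'}T_{K-1}\cdots T_0$, and we show that some realization of the $c_k$ works.

The error $y_k=T_{k-1}\cdots T_0f-f_k$ satisfies $y_0=0$ and
\[
y_{k+1}=T_ky_k+\big(T_kf_k-\tfrac12(f_k^0+f_k^1)\big)+(c_{k+1}-\tfrac12)hv_k .
\]
The last term has conditional mean zero given $c_1,\dots,c_k$. By (c) and Cauchy--Schwarz, the middle term has root mean square at most $b_k=h(\Phi\,\E d_k)^{1/4}+h^2$. Hence $a_k=(\E\|y_k\|_2^2)^{1/2}$ satisfies $a_{k+1}^2\le(a_k+b_k)^2+h^2\Phi/4$. By induction, H\"older's inequality and \eqref{dissip},
\[
a_K\le\sum_{k<K}b_k+\tfrac h2\sqrt{K\Phi}=O(K^{-1/4}).
\]
On the other hand, (a) gives
\[
\E\|f_{k+1}\|_2^2-\E\|f_k\|_2^2\ge nh-h\,\E\langle f_k,v_k\rangle\ge-h\sqrt{nh\Phi},
\]
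so that $\E\|f_K\|_2^2\ge\|f\|_2^2-O(K^{-1/2})$. Since $\|\theta f-f_K\|_2\le\|y_K\|_2$ and $\|\theta f\|_2\le\|f\|_2$, the probability that $\|\theta f\|_2\ge\|f\|_2-\eta$ tends to $1$ as $K\to\infty$.

Finally, let $W=h\sum_{k=0}^K\sqrt{\Phi_k}$. By (a), $\|f_K-f-\eps S\|_2\le W$. We have $R_{k+1}\subset R_k\langle S^{k+1}\rangle$ for all $k$. Thus $R'\subset R*L$ and $E_{R'}S^k=E_{R'}E_{R_k}S^k$. As $\|E_{R_k}S^k\|_2=\sqrt{h\Phi_k}$, this gives $\eps\|E_{R'}S\|_2\le W$. By \eqref{dissip}, $\E W\le C\eps^2/2$. So \eqref{move} holds with probability at least $1/2$.
\end{proof}

\subsection{An ergodicity lemma}

We next identify the vectors that resist these motions. For $p\in N$ let $\varphi_p(s)=\|E_{[x+\sqrt sG]}p\|_2^2$. With $g=f+\sqrt rG'$ as above, the isomorphism $G\mapsto G''$ carries $[x+\sqrt{\sigma^2+r}\,G]$ onto $[g]$. By \eqref{incl}, $E_{[g]}p=E_{[g]}E_Rp$. Hence
\begin{equation}\label{mart}
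\varphi_p(\sigma^2)-\varphi_p(\sigma^2+r)=\|E_Rp-E_{[g]}p\|_2^2 .
\end{equation}
In particular $\varphi_p$ is nonincreasing. Fix a countable $\|\cdot\|_2$-dense set $\mathcal D\subset N$. We call $\sigma$ \emph{regular} if $\varphi_p$ is differentiable at $\sigma^2$ for every $p\in\mathcal D$. Almost every $\sigma$ is regular. (Dabrowski obtains regularity at almost every time from a reversed martingale in a similar way in \cite{Da3}.)

\begin{lemma}\label{ergodic}
Let $\sigma$ be regular and let $\eps$ tend to $0$ along a sequence. Let $R_\eps\supset Q$ be saturated subalgebras of $N_1*L$ satisfying \eqref{move}. Suppose that $w^\eps\in L^2(R)$ converge in norm to $w$, and that $\dist(w^\eps,R_\eps)=o(\eps)$. Then $\langle w,pG_iq\rangle=0$ for all $p,q\in N$ and all $i$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Fix $r>0$, $g=f+\sqrt rG'$ and $z\in[g]$. Let $z=z_0+z_1\#G'+\cdots$ be its chaos expansion in $N_1\langle G'\rangle$. We claim that there are $z_0^\eps\in R$ with $\|z_0^\eps\|\le\|z\|$, $\|z_0^\eps-z_0\|_2\to0$ and
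\begin{equation}\label{core}
\dist\big(z_0^\eps+\eps r^{-1/2}z_1\#S,\ R_\eps\big)=o(\eps).
\end{equation}

We work in $(N_1*L)\langle G'\rangle$. Let $\rho$ be the rotation of $(G',S)$ with $\rho(G')=\cos\phi\,G'+\sin\phi\,S$, where $\sin\phi=\eps r^{-1/2}$. The algebras $B=R\langle G'\rangle$ and $B'=\rho^{-1}(R_\eps\langle G'\rangle)$ are saturated and contain $Q$. Since $\rho(g)=f+\eps S+\sqrt r\cos\phi\,G'$, we have $\dist(g,B')\le C\eps^2$.

The positive contraction $P=E_BE_{B'}E_B$ satisfies $\langle(1-P)y,y\rangle=\dist(y,B')^2$ for $y\in L^2(B)$. Take $m=\lceil\eps^{-3}\rceil$. Then $\langle(1-P^m)g,g\rangle\le mC^2\eps^4\to0$. By Lemma \ref{sat}(iii), the elements $z^\eps=P^mz\in B$ converge to $z$. Moreover
\[
\dist(z^\eps,B')^2=\langle(1-P)P^{2m}z,z\rangle\le\|z\|_2^2/2m=o(\eps^2).
\]
The contraction $E_{N_1*L}\,\rho$ maps $B'$ into $R_\eps$. It maps the $k$-th chaos of $G'$ to that of $S$, with a factor $\sin^k\phi$. So it sends $z^\eps$ to $z_0^\eps+\eps r^{-1/2}z_1^\eps\#S+O(\eps^2)$. As $z_1^\eps\to z_1$, the claim follows.

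\emph{Step 2.} For $p\in\mathcal D$ and $u=E_Rp$, there are $u^\eps\in R$ with
\[
\|u^\eps\|\le\|p\|,\qquad\|u^\eps-u\|_2\to0,\qquad\dist(u^\eps,R_\eps)=O(\eps).
\]
Indeed, take $z=E_{[g]}p$. By regularity and \eqref{mart}, $\|z-u\|_2\le C_p\sqrt r$, with $C_p$ independent of $r$. Thus $\|z_0-u\|_2$ and $\|z_1\|_2$ are at most $C_p\sqrt r$. By \eqref{core}, $\limsup_\eps\eps^{-1}\dist(z_0^\eps,R_\eps)\le C_p$ for each $r$. It remains to let $r$ tend to $0$ slowly enough with $\eps$.

\emph{Step 3.} It suffices to treat $p,q\in\mathcal D$. Let $u^\eps\to u=E_Rp$ and $v^\eps\to v=E_Rq$ be given by Step 2, and put
\[
J_\eps=\eps^{-1}E_{R_\eps}(u^\eps S_iv^\eps).
\]
Replacing $u^\eps$ and $v^\eps$ by their expectations on $R_\eps$ changes $J_\eps$ by $O(1)$. By the second inequality in \eqref{move}, $J_\eps$ is therefore bounded in $L^2$. Passing to a subsequence, we may assume that it has a weak limit $J$.

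The vector $u^\eps S_iv^\eps$ is orthogonal to $N_1$. Hence
\[
\langle w,J\rangle=\lim\langle w^\eps,J_\eps\rangle=\lim\eps^{-1}\langle E_{R_\eps}w^\eps-w^\eps,u^\eps S_iv^\eps\rangle=0 .
\]
For $z$ as in Step 1, the same computation with the vectors in \eqref{core} gives
\[
\langle z_0,J\rangle=r^{-1/2}\langle z_{1,i},u\otimes v\rangle=r^{-1/2}\langle z,pG'_iq\rangle=\sigma^{-1}\langle z_0,pG_iq\rangle .
\]
The second equality holds because $z\in R\langle G'\rangle$, and the third one follows from \eqref{score}.

The vectors $z_0$ are dense in $L^2(R)$ when $r$ varies. Indeed $E_{[g]}f\to f$ as $r\to0$, so $E_{[g]}y\to y$ for every $y\in R$, by Lemma \ref{sat}(iii). We conclude that $\langle w,pG_iq\rangle=\sigma\langle w,J\rangle=0$.
\end{proof}

\subsection{The density theorem}

\begin{theorem}\label{density}
If $N$ is stable, then $\Aut(N)$ is weakly dense in $\cS(N)$.
\end{theorem}

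\begin{proof}
For a tuple $x$ in $L^2(N)$ and $\eta>0$, consider the weakly open set
\[
O(x,\eta)=\{T\in\cS(N):\|x\|_2^2-\|Tx\|_2^2<\eta\}.
\]
Suppose that all these sets are dense. By Baire's theorem, the isometries then form a dense $G_\delta$ in $\cS(N)$. So do their adjoints, and the intersection of the two sets is $\Aut(N)$.

Let $\cS'$ be the intersection of the closures of the sets $O(x,\eta)$. It is closed and contains $\Aut(N)$. It is also a semigroup: given $T,T'\in\cS'$, first approximate $T'$ by $T'_1\in O(x,\eta/2)$, and then approximate $T$ by $T_1\in O(T_1'x,\eta/2)$. It remains to show that $E_Q\in\cS'$ when $Q=\ker\delta$, for an admissible $\delta$ with domain $A$.

For a contraction $T$, the quantity $(\|x\|_2^2-\|Tx\|_2^2)^{1/2}$ is a seminorm in $x$, dominated by $\|x\|_2$. So it suffices to find, for every self-adjoint $x\in A^n$ and every regular $\sigma$, operators $T_l\in\cS(N_1*L)$ with
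\begin{equation}\label{goal}
\|T_lf\|_2\to\|f\|_2,\qquad E_NT_lx\to E_Qx\ \text{ weakly}.
\end{equation}
Indeed, we then have $\limsup_l(\|x\|_2^2-\|T_lx\|_2^2)\le n\sigma^2$, the number $\sigma$ can be taken arbitrarily small, and we return to $N$ by conjugating with the isomorphisms $\beta_j$ of Lemma \ref{sat}.

Call a sequence $T_l\in\cS(N_1*L)$ \emph{good} if each $T_l$ fixes $Q$ and has range in $L^2(R*L)$, and if $\|T_lf\|_2\to\|f\|_2$. Let $\cO\subset L^2(R)^n$ be the set of weak limits of $E_RT_lx$ along good sequences. It contains $E_Rx$, and it is weakly compact by a diagonal argument. Its elements of minimal norm therefore form a nonempty, norm compact set $\cO_0$. Note that $E_Qw=E_Qx$ for all $w\in\cO$.

Fix $w\in\cO_0$ and $\eps>0$. Proposition \ref{langevin}, with $\eta=1/k$, gives algebras $R'_k$ and a good sequence $\theta_k$. We may assume that the operators $E_R\theta_k|_{L^2(R)}$ converge weakly to a contraction $U$.

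We claim that $Uw\in\cO$. Let $(T_l)$ be a good sequence for $w$, acting on $N_1*L'$ for another copy $L'$ of $L$. On $N_1*L*L'$ put
\[
T_{k,l}=(\theta_k*\id_{L'})(T_l*\id_L).
\]
This operator fixes $Q$ and has range in $L^2(R*L*L')$. By Lemma \ref{sat}(iii), $\theta_k^*\theta_k\to1$ on $L^2(R)$. Hence $\theta_k^*\theta_k*\id_{L'}\to1$ on $L^2(R*L')$, and $\|T_{k,l}f\|_2\to\|T_lf\|_2$ as $k\to\infty$. Moreover $E_RT_{k,l}x=E_R\theta_kE_RT_lx$. This tends weakly to $Uw$ when $k\to\infty$ and then $l\to\infty$. Since $L*L'\cong L$, a diagonal sequence proves the claim.

By minimality, $\|Uw\|_2=\|w\|_2$. Thus $w^\eps:=Uw$ belongs to $\cO_0$, and $\theta_kw\to w^\eps$ in norm. For $k$ large, the algebra $R_\eps=R'_k$ therefore satisfies $\dist(w^\eps,R_\eps)\le\eps^2$.

Along a sequence $\eps\to0$, the tuples $w^\eps$ converge in norm to some $w'\in\cO_0$. By Lemma \ref{ergodic}, each coordinate $y$ of $w'$ has $y_1=0$ in its chaos expansion in $N\langle G\rangle$.

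We now use $\delta$. Put $a_j=-\sigma^{-1}\delta(x_j)$. Then $\delta^a(f)=0$ and $Q\subset\ker\delta^a$, so $R\subset\ker\delta^a$. Choose $y^k\to y$ in the domain of $\delta^a$ with $\|\delta^a(y^k)\|_1\to0$. Since $\|y^k_{1,j}a_j\|_1\le\|y^k_{1,j}\|_2\|a_j\|_2\to0$, formula \eqref{slice} gives $\|\delta(y^k_0)\|_1\to0$. Hence $E_Ny\in L^2(Q)$.

It follows that $E_Nw'=E_Qw'=E_Qx$. A good sequence for $w'$ satisfies $E_NT_l=E_NE_RT_l$, and thus it satisfies \eqref{goal}.
\end{proof}

\section{Transport under finite Fisher information}

For a self-adjoint $n$-tuple $Y$ in a von Neumann algebra $M$, define
\[
D(Y:M)=\inf\Big\{\|Y-Y'\|_2+\|\xi-Y'\|_2+\Big(\sum_{i,j}\|\delta_i(Y'_j)-\mathbf 1_{i=j}\,1\otimes1\|_2^2\Big)^{1/2}\Big\}.
\]
The infimum is over admissible derivations $\delta_1,\dots,\delta_n$ of $M$, with conjugate variables $\xi_i$, and over self-adjoint tuples $Y'$ in their domains. This quantity combines the Fisher information relative to the semicircular law with the free Stein discrepancy of \cite{FN}. It depends on $M$ because the derivations have to be densely defined in $M$.

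\begin{theorem}\label{transport}
Let $S$ consist of $n$ of the semicircular generators of $L$. Then
\[
\inf_{\theta\in\Aut(M*L)}\|\theta(Y)-S\|_2\le D(Y:M).
\]
In particular, if $M=W^*(Y)$ and $\Phi^*(Y)<\infty$, then the left side is at most $(\Phi^*(Y)+\|Y\|_2^2-2n)^{1/2}$.
\end{theorem}

\begin{proof}
It is enough to prove \eqref{intro}. Denote the two terms of its right side by $\alpha$ and $\beta$. Put $f(\phi)=\cos\phi\,Y+\sin\phi\,S$. For $0<\phi\le\pi/2$, let $E_\phi$ be the expectation onto $[f(\phi)]_\C\subset M*L$.

Extend $\delta_i$ to $M*L$ by sending $S_j$ to $-\cot\phi\,\delta_i(Y_j)$ and the other generators of $L$ to $0$. The extension vanishes on $f(\phi)$. So Lemma \ref{kernel} gives
\[
E_\phi\Big(\sin\phi\,\xi_i-\cos\phi\sum_j\delta_i(Y_j)^\star\#S_j\Big)=0 .
\]
Adding this to $E_\phi f_i'(\phi)=E_\phi(\cos\phi\,S_i-\sin\phi\,Y_i)$, we obtain
\begin{equation}\label{speed}
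\|E_\phi f'(\phi)\|_2\le\alpha\sin\phi+\beta\cos\phi .
\end{equation}

Now let $\phi_k=k\pi/2m$, $P_k=E_{\phi_k}$, $\Delta_k=f(\phi_k)-f(\phi_{k-1})$ and $T=P_m\cdots P_1\in\cS(M*L)$. Write $\mathcal K=L^2(M*L)^n$. Define isometries $V_k:\mathcal K\to\mathcal K\oplus\bigoplus_{l=1}^m\mathcal K$ by
\[
V_ky=\Big(P_m\cdots P_ky\ ;\ \big((1-P_l)P_{l-1}\cdots P_ky\big)_{l\ge k}\Big),
\]
the coordinates $l<k$ being zero. Since $P_k$ fixes $f(\phi_k)$, we have $V_kf(\phi_k)=V_{k+1}f(\phi_k)$ for $k<m$, and $V_mS=(S;0)$. Hence $(S;0)-V_1Y=\sum_kV_k\Delta_k$. The vectors $V_k(1-P_k)\Delta_k$ are mutually orthogonal. Therefore
\[
\big(\|Y\|_2^2+\|S\|_2^2-2\langle TY,S\rangle\big)^{1/2}=\|(S;0)-V_1Y\|\le\sum_k\|P_k\Delta_k\|_2+\Big(\sum_k\|\Delta_k\|_2^2\Big)^{1/2}.
\]
By \eqref{speed}, the right side is at most $\alpha+\beta+o(1)$ as $m\to\infty$. The left side is weakly continuous in $T$, and it equals $\|TY-S\|_2$ when $T$ is an automorphism. So Theorem \ref{density} gives \eqref{intro}.

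For the last assertion, take the free difference quotients, for which $\beta=0$ and $\langle\xi,Y\rangle=n$.
\end{proof}

When $D(Y:M)=0$, the algebra $W^*(Y)$ is thus approximately a free factor of $M*L$. Combined with Popa's free malleable deformation \cite{Po}, this lets us approximate amalgamated free products by ordinary ones. Recall that Connes embeddability passes to increasing unions, to separable subalgebras of ultrapowers and to free products \cite{VoA}.

\begin{theorem}\label{amalgam}
Let $B\subset M$ be generated by a semicircular family $(Y_j)$, finite or countable. Assume that $D(Y_1,\dots,Y_n:M)=0$ for every $n$. Then for every $N\supset B$ there is an embedding
\[
M*_BN\hookrightarrow(N*M*L)^\omega
\]
which is the identity on $N$. In particular, if $M$ and $N$ are Connes embeddable, so is $M*_BN$.
\end{theorem}

\begin{proof}
Theorem \ref{transport} gives homomorphisms $\theta_k:M\to M*L$ with $\|\theta_k(Y_j)-S_j\|_2\to0$ for each $j$, where the $S_j$ are among the generators of $L$. Let $B_1=W^*(S_j)_j$, and let $\iota:B\to B_1$ be the isomorphism $Y_j\mapsto S_j$. Then $\theta_k(b)\to\iota(b)$ for $b\in B$. If $x\in M$ is orthogonal to $B$, then $\theta_k(x)\perp\theta_k(b)$, so $E_{B_1}\theta_k(x)\to0$ weakly. We first make this convergence strong.

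Add a new semicircular family $(S'_j)$ and put $P=(M*L)\langle S'\rangle$. Let $t=(t_j)$ be a finitely supported family in $[0,1)$. Let $\rho_t\in\Aut(P)$ be the rotation of the pairs $(S_j,S_j')$ with $\rho_t(S_j)=t_jS_j+(1-t_j^2)^{1/2}S'_j$. On $M*L$ we have $E_{B_1}\rho_t=\mathcal F(t)E_{B_1}$, and $\mathcal F(t)$ is compact on $L^2(B_1)$. Hence $\|E_{B_1}\rho_t\theta_k(x)\|_2\to0$ for $x\perp B$.

Letting each $t_j$ tend to $1$ and taking a diagonal sequence, we obtain homomorphisms $\pi_l:M\to P$ with
\[
\|\pi_l(b)-\iota(b)\|_2\to0\quad(b\in B),\qquad\|E_{B_1}\pi_l(x)\|_2\to0\quad(x\perp B).
\]
Now $P=B_1*P_0$, where $P_0\cong M*L$ is generated by $M$ and the remaining semicircular elements. Identifying $B_1$ with $B\subset N$ through $\iota$, we have $P*_BN=P_0*N$.

In this algebra, consider an alternating product of elements $\pi_l(x_i)$ and $y_i$, with $x_i\in M\ominus B$ and $y_i\in N\ominus B$. Replacing each $\pi_l(x_i)$ by $\pi_l(x_i)-E_B\pi_l(x_i)$ changes the product by $o(1)$ in $\|\cdot\|_2$, and makes it orthogonal to $B$. Therefore the homomorphism $\pi=(\pi_l)_l:M\to(P_0*N)^\omega$ is the identity on $B$, and $\pi(M)$ is free from $N$ with amalgamation over $B$.
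\end{proof}

\section{Hyperlinearity of one-relator groups}

Groups are countable. A group $\Gamma$ is hyperlinear if and only if $L\Gamma$ is Connes embeddable (see \cite{Pe}). Let $F\le\Gamma$ be a free subgroup with basis $(g_j)$. We call $F$ \emph{$\ell^2$-independent} in $\Gamma$ if, for every $n$, the set
\[
\{(c(g_1),\dots,c(g_n)):c\in Z^1(\Gamma,\ell^2\Gamma)\}
\]
is dense in $(\ell^2\Gamma)^n$. This is a cohomological form of the notion of Antol\'in and Jaikin-Zapirain \cite{AJ}. Taking real parts shows that real vectors are then approximated by real cocycles.

\begin{lemma}\label{cocycle}
Let $F\le\Gamma$ be free and $\ell^2$-independent, and let $Y_j$ be a standard semicircular generator of $W^*(u_{g_j})$. Then $D(Y_1,\dots,Y_n:L\Gamma)=0$ for every $n$.
\end{lemma}

\begin{proof}
For a real cocycle $c$, put
\[
\delta_c(u_g)=\sqrt{-1}\sum_{h\in\Gamma}c(g)(h)\,u_h\otimes u_{h^{-1}g}.
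\]
The cocycle identity makes $\delta_c$ a derivation on $\C\Gamma$. The identity $c(g^{-1})(h)=-c(g)(gh)$ gives $\delta_c(x^*)=\delta_c(x)^\dagger$. As $c(1)=0$, the conjugate variable of $\delta_c$ is $0$.

Let $a$ be a real element of the algebraic tensor product $\C\Gamma\otimes\C\Gamma$. Then $\delta_c(\cdot)a$ is admissible, with conjugate variable $\delta_c^*(a^\star)$. This is computed by the Leibniz rule, as in \cite[\S4]{Vo5}:
\begin{equation}\label{adjoint}
\delta_c^*(p\otimes q)=-(\id\otimes\tau)(\delta_c(p))\,q-p\,(\tau\otimes\id)(\delta_c(q)).
\end{equation}
Consider the coboundary $c_0(g)=\mathbf 1_g-\mathbf 1_1$, and $a=-\sqrt{-1}\,\zeta$ with $\zeta^\dagger=-\zeta$. Then $\delta_{c_0}(x)a=[x,\zeta]$. The conjugate variable of this inner derivation is $\xi_\zeta=((\id\otimes\tau-\tau\otimes\id)\zeta)^*$, which is continuous in $\zeta$ for $\|\cdot\|_2$.

View $W^*(Y_i)\bar\otimes W^*(Y_i)$ as functions of two independent semicircular variables $s,t$, and take
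\[
\zeta_i(s,t)=\frac{s-t}{(s-t)^2+\eps^2}.
\]
As $\eps\to0$, $[Y_i,\zeta_i]\to1\otimes1$ in $L^2$. Also $\xi_{\zeta_i}\to Y_i$, because $\xi_{\zeta_i}$ is twice the real part of the semicircular Cauchy transform at height $\eps$.

Fix a small $\eps$. Approximate $Y_i$ in $\|\cdot\|_2$ by a self-adjoint Laurent polynomial $Y_i'$ in $u_{g_i}$. Then approximate $\zeta_i$ in $\|\cdot\|_2$ by an algebraic tensor $\zeta_i'=-\zeta_i'^\dagger$ of such polynomials. In this way $[Y'_i,\zeta'_i]$ is as close as we wish to $1\otimes1$, and $\xi_{\zeta_i'}$ to $Y'_i$.

Finally, choose real cocycles $c$ with $c(g_i)\to c_0(g_i)$ and $c(g_j)\to0$ for $j\ne i$, $j\le n$. Put $\delta_i=-\sqrt{-1}\,\delta_c(\cdot)\zeta'_i$. Then $\delta_i(Y'_j)\to\mathbf 1_{i=j}[Y_i',\zeta_i']$. By \eqref{adjoint}, the conjugate variable of $\delta_i$ tends to $\xi_{\zeta'_i}$.
\end{proof}

\begin{theorem}\label{groups}
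Let $\Gamma$ be hyperlinear, and let $F\le\Gamma$ be free and $\ell^2$-independent.
\begin{enumerate}
\item[(i)] For every hyperlinear group $\Lambda$ containing $F$, the group $\Gamma*_F\Lambda$ is hyperlinear.
\item[(ii)] For every injective homomorphism $\psi:F\to\Gamma$, the HNN extension $\langle\Gamma,t\mid tgt^{-1}=\psi(g),\ g\in F\rangle$ is hyperlinear.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $L(\Gamma*_F\Lambda)=L\Gamma*_{LF}L\Lambda$, part (i) follows from Lemma \ref{cocycle} and Theorem \ref{amalgam}.

The group in (ii) is $K\rtimes\Z$, where $K$ is generated by the groups $\Gamma_m=t^m\Gamma t^{-m}$, $m\in\Z$. The subgroup $K_m$ generated by $\Gamma_0,\dots,\Gamma_m$ is the free product of $K_{m-1}$ and $\Gamma_m$ amalgamated over $t^mFt^{-m}$. By (i) and induction, each $K_m$ is hyperlinear. So is $K$, the increasing union of the groups $t^{-m}K_{2m}t^m$. Finally, $LK\rtimes\Z$ embeds in $\prod_\omega M_k(LK)$: send $x\in LK$ to $\mathrm{diag}(t^{-i}xt^i)_{0\le i<k}$ and $t$ to the cyclic shift.
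\end{proof}

Let $\Gamma=\langle\mathcal X\mid r\rangle$ with $r$ cyclically reduced. A \emph{Magnus subgroup} is generated by a subset of $\mathcal X$ that omits a letter occurring in $r$. By the Freiheitssatz, it is free on this subset. We use four known results.
\begin{enumerate}
\item[(G1)] No nonempty proper subword of $r$ is trivial in $\Gamma$ \cite{We}.
\item[(G2)] If $\Gamma$ is torsion-free, it is locally indicable \cite{Br}, hence left orderable. Consequently every nonzero element of $\C\Gamma$ is invertible in the algebra $\mathcal U(\Gamma)$ of operators affiliated with $L\Gamma$ (\cite{Li}, see also \cite{DL}).
\item[(G3)] Suppose that $r$ involves at least two letters. Then $\Gamma$ embeds in a group $\Gamma'$, equal to $\Gamma$ or to an amalgam $\Gamma*_\Z\Z$, which is an HNN extension along Magnus subgroups of a one-relator group with a shorter relator \cite[Chapter IV, \S5]{LS}.
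\item[(G4)] If $\Gamma$ has torsion, it is residually finite \cite{Wi}.
\end{enumerate}

\begin{lemma}\label{magnus}
The Magnus subgroups of a torsion-free one-relator group are $\ell^2$-independent.
\end{lemma}

\begin{proof}
Let $y$ be an omitted letter occurring in $r$, and let $x_1,\dots,x_n$ be distinct generators other than $y$. Let $r_y,r_1,\dots,r_n\in\Z\Gamma$ be the corresponding Fox derivatives of $r$. Put $c(x_j)=v_j$, $c(y)=v$, and $c=0$ on the remaining generators. This defines a cocycle of $\Gamma$ exactly when $r_yv+\sum_jr_jv_j=0$.

Let $p_k$ be the prefix of $r$ of length $k$. A letter $y$ in position $k$ contributes $p_{k-1}$ to $r_y$, and a letter $y^{-1}$ in position $k$ contributes $-p_k$. By (G1), and since $r$ is cyclically reduced, these elements of $\Gamma$ are distinct. So $r_y\ne0$, and $r_y$ is invertible in $\mathcal U(\Gamma)$ by (G2).

Given $v_j\in\C\Gamma$, let $v=-r_y^{-1}\sum_jr_jv_j\in\mathcal U(\Gamma)$. Choose projections $q_k\uparrow1$ in $L\Gamma$ such that $vq_k$ is bounded. The values $v_jq_k$ and $vq_k$ define cocycles into $\ell^2\Gamma$, and $v_jq_k\to v_j$.
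\end{proof}

\begin{theorem}\label{onerel}
Every one-relator group is hyperlinear.
\end{theorem}

\begin{proof}
Residually finite groups are hyperlinear, so by (G4) we may assume that $\Gamma$ is torsion-free. We argue by induction on the length of $r$. If $r$ involves at most one letter, then $\Gamma$ is free. Otherwise, the group $\Gamma'$ of (G3) is torsion-free, and so is the base of this HNN extension. The base is hyperlinear by induction, and its Magnus subgroups are $\ell^2$-independent by Lemma \ref{magnus}. By Theorem \ref{groups}(ii), $\Gamma'$ is hyperlinear, and so is its subgroup $\Gamma$.
\end{proof}

We end with a Freiheitssatz for random matrices. When the exponent sum of $y$ is nonzero, exact solutions exist by the theorem of Gerstenhaber and Rothaus \cite{GR}. Here the exponent sum is arbitrary.

\begin{corollary}
Let $r(x_1,\dots,x_n,y)$ be a cyclically reduced word involving $y$, and let $U_1,\dots,U_n$ be independent Haar distributed elements of $U(k)$. Then, for the normalized Hilbert--Schmidt norm,
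\[
\min_{V\in U(k)}\|r(U_1,\dots,U_n,V)-1\|_2\longrightarrow0\quad\text{in probability as }k\to\infty .
\]
\end{corollary}

\begin{proof}
Replacing $r$ by a root, we may assume that $r$ is not a proper power. Then $\Gamma=\langle x_1,\dots,x_n,y\mid r\rangle$ is torsion-free \cite[Chapter IV, \S5]{LS}. Let $u_j=u_{x_j}$, and apply Theorem \ref{amalgam} to $N=B=W^*(u_1,\dots,u_n)\subset M=L\Gamma$.

For each $\eps>0$ we obtain a unitary $V\in B*(M*L)$ with $\|r(u,V)-1\|_2<\eps$. By Kaplansky's theorem, we may take $V=e^{ih(u,z)}$, where $h$ is a self-adjoint $*$-polynomial and $z$ is a finite tuple in the free factor $M*L$. By Theorem \ref{onerel}, $M*L$ is Connes embeddable. So $z$ is the limit in distribution of uniformly bounded deterministic tuples $z^{(k)}$ of $k\times k$ matrices. By asymptotic freeness \cite{VoA}, $\|r(U,e^{ih(U,z^{(k)})})-1\|_2$ converges in probability to $\|r(u,V)-1\|_2$.
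\end{proof}

\end{document}
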